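\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\nr}[1]{\langle #1\rangle}

\title{Type II singularities and the threshold for blowup\\ of wave maps in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth corotational wave maps from $\RR^{1,d}$ to $\mathbb S^d$ for $d\geq 8$.
We classify all singularities at which the gradient at the origin grows faster than the self-similar rate.
They concentrate a harmonic map, their rate is either quantized or faster than any power, and they are nongeneric.
We then prove that the solutions with the slowest rate form a Lipschitz hypersurface which, near suitable finite-energy data, separates dispersion from blowup.
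\end{abstract}
\maketitle

\section{Introduction}
\noindent A corotational map from Minkowski space $\RR^{1,d}$ to the sphere $\mathbb S^d$ has the form
$(\frac xr\sin\psi(t,r),\cos\psi(t,r))$ with $r=|x|$. It is a \emph{wave map} if
\begin{equation}\label{eq:wm}
\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\frac{d-1}{2r^2}\sin(2\psi)=0 .
\end{equation}
We take the data $\mb f=(\psi,\psi_t)|_{t=0}$ from the Fr\'echet space $\mc X$ of pairs of smooth odd functions of $r$, with locally uniform convergence of all derivatives.
We write $T=T(\mb f)\in(0,\infty]$ for the lifespan of the smooth solution and set
\[ h(t):=\psi_r(t,0). \]

For $d\geq3$, Eq.~\eqref{eq:wm} is energy-supercritical and has the self-similar solution \cite{Sha88,TurSpe90,BizBie15}
\begin{equation}\label{eq:ss}
2\arctan\Big(\frac{r}{\sqrt{d-2}\,(T-t)}\Big),
\end{equation}
for which $(T-t)h(t)$ is constant.
The mode stability theorem of Costin, Donninger and Xia \cite{CDX16} and its successors show that this blowup is stable.
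They were motivated by the numerical work \cite{BCT00}, which raises two questions beyond the reach of a stability analysis of \eqref{eq:ss}.
Which other singularities occur, and are they exceptional? What separates dispersion from blowup?
We address both questions for $d\geq8$.

\subsection{Type II blowup}
We say that a solution is of \emph{type II} if $T<\infty$ and $(T-t)|h(t)|\to\infty$ as $t\to T$.
Let $Q$ be the smooth static solution with $Q(0)=0$ and $Q'(0)=1$. For $d\geq7$ we have \cite{Bie15,GIN18}
\begin{equation}\label{eq:Qas}
Q(r)=\frac\pi2-a_0r^{-\gamma}+o(r^{-\gamma})\quad(r\to\infty),\qquad a_0>0,\qquad
\gamma=\frac{d-2-\sqrt{d^2-8d+8}}{2}.
\end{equation}
The following heuristic explains our results.
Near the equator $\psi=\frac\pi2$, the function $r^\gamma(\frac\pi2-\psi)$ is approximately a free radial wave in dimension $d-2\gamma$.
Its value $c(t)$ at the origin is smooth, and matching with $Q(h(t)r)$ suggests $h\sim c^{-1/\gamma}$.
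A zero of $c$ of order $\ell>\gamma$ should therefore produce type II blowup.
A double zero should be the borderline between $c>0$ and a change of sign.

\subsection{Known results}
For $d=3$, the stability of \eqref{eq:ss} follows from \cite{Don11,CDX16}.
It is now known for all $d\geq3$ \cite{CDG17,Glo22}, even without symmetry \cite{DonMos26}.
Numerically, \eqref{eq:ss} describes generic blowup \cite{BCT00,BizBie15}.
For $3\leq d\leq6$ the threshold for blowup is conjectured to be the stable manifold of a second self-similar solution \cite{BCT00,BBM17}.
Biernat, Bizo\'n and Maliborski \cite{BBM17} note that the threshold is of a different nature in higher dimensions and leave that case open.

The work closest to ours is due to Ghoul, Ibrahim and Nguyen \cite{GIN18}, who build on \cite{MRR15,Col18}.
For $d\geq7$ and every integer $\ell>\gamma$ they construct solutions with $h(t)\sim\kappa(T-t)^{-\ell/\gamma}$.
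They ask when the converse holds and whether other rates occur, and they leave open the manifold structure of their set of data.
For the radial supercritical heat equation, type II rates were classified by Mizoguchi \cite{Miz11}, and threshold solutions were studied by Matano and Merle \cite{MatMer11}.
Those proofs count intersections of solutions, a tool that is not available for wave equations.
We know of no earlier classification of this kind for supercritical wave maps, and of no rigorous description of a part of their threshold.

\subsection{Content of the paper}
From now on $d\geq8$, so that $1<\gamma<\frac85$.
The first result assumes neither a profile nor closeness to a given solution.

\begin{Theorem}\label{thm:class}
There is a constant $H_0=H_0(d)$ with the following property. Suppose that $T<\infty$ and
\begin{equation}\label{eq:hyp}
\liminf_{t\to T}\,(T-t)|h(t)|>H_0 .
\end{equation}
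Then, after replacing $\psi$ by $-\psi$ if necessary, $h(t)\to+\infty$ and $\psi(t,r/h(t))\to Q(r)$ locally uniformly as $t\to T$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] There is an integer $\ell\geq2$ such that $(T-t)^{\ell/\gamma}h(t)$ has a finite positive limit.
\item[(ii)] $(T-t)^jh(t)\to\infty$ for every $j$.
\end{enumerate}
\end{Theorem}

In case (i) we call $\ell$ the \emph{order} of the solution.

\begin{Theorem}\label{thm:meagre}
The data whose solutions satisfy $T<\infty$ and \eqref{eq:hyp} form a meagre subset of $\mc X$. In particular, type II blowup is nongeneric.
\end{Theorem}

The next two theorems describe the threshold. We write $a\asymp b$ if $a/b$ lies between two positive constants.

\begin{Theorem}\label{thm:thr}
Let $\mb f_*$ be the data of a type II solution of order $2$.
There exist $T_1>T(\mb f_*)$, a compactly supported $\mb g\in\mc X$, a neighborhood $\mc U$ of $\mb f_*$, a number $s_0>0$, and a function $s_*:\mc U\to(-s_0,s_0)$ with the following properties.
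The function $s_*$ vanishes at $\mb f_*$ and is Lipschitz with respect to a $C^k$ norm on a bounded interval.
For $\mb f\in\mc U$ and $|s|\leq s_0$, put $p=s-s_*(\mb f)$ and consider the solution with data $\mb f+s\mb g$.
\begin{enumerate}
\item[(i)] If $p=0$, it is of type II and order $2$, with blowup time $T_c=T_c(\mb f)<T_1$.
\item[(ii)] If $p<0$, it blows up before $T_c$.
\item[(iii)] If $p>0$, it is smooth on $[0,T_1]$, and for $t$ in a fixed neighborhood of $T(\mb f_*)$,
\[ |h(t)|\asymp\big(p+(t-T_c)^2\big)^{-1/\gamma}. \]
\end{enumerate}
\end{Theorem}

Thus the peak gradient of a subcritical solution scales like $p^{-1/\gamma}$, with an exponent that depends only on $d$.

\begin{Theorem}\label{thm:disp}
There exist finite-energy data $\mb f_*$ as in Theorem \ref{thm:thr} with the following property.
Given $\rho>0$, we can choose $\mc U$ and $s_0$ such that, whenever $\mb f-\mb f_*$ is supported in $r\leq\rho$, the solutions in \textup{(iii)} are global and satisfy $\|\psi(t,\cdot)\|_{L^\infty}\to0$ as $t\to\infty$.
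\end{Theorem}

These results have limits.
Theorems \ref{thm:thr} and \ref{thm:disp} describe the threshold in an open set of data, and we do not claim that the entire threshold has this form.
We do not identify the blowup profile for $p<0$, nor do we decide whether case (ii) of Theorem \ref{thm:class} occurs.
Solutions for which $(T-t)|h(t)|$ is unbounded but \eqref{eq:hyp} fails are sometimes also called type II, and they are not covered.
The method does not apply to $d\leq7$.

The proofs rest on three observations.
First, if $r$ is regarded as the evolution variable, Eq.~\eqref{eq:wm} obeys a comparison principle, which confines every smooth solution to a hemisphere inside backward light cones.
The argument is a maximum principle of the classical hyperbolic kind \cite[Chapter 4]{ProWei67}, and the role of the dimension goes back to the stability of the equator map \cite{JagKau83}.
Second, an inward energy in the spirit of Shen \cite{She19} decreases for the \emph{difference} of two solutions, however large it is.
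Third, the classical Abel transform for the Euler--Poisson--Darboux equation gives a rigorous meaning to the function $c$, using only derivatives along outgoing light rays.
Two technical proofs are deferred to the Appendix.

\section{Proof of Theorem \ref{thm:class}}

\subsection{Preparatory remarks}
Let $n=\frac{d-1}2\geq\frac72$, so that $\gamma^2-(2n-1)\gamma+2n=0$. We use the variables
\[ u=t-r,\qquad v=t+r,\qquad \sigma=v-u=2r, \]
in which Eq.~\eqref{eq:wm} reads
\begin{equation}\label{eq:null}
\partial_u\partial_v(\sigma^n\psi)+\sigma^{n-2}F(\psi)=0,\qquad F(\psi)=n(n-1)\psi+n\sin(2\psi).
\end{equation}
Note that $F'\geq n(n-3)>0$.

We use the following standard facts about the Cauchy problem.
Away from the axis $r=0$, Eq.~\eqref{eq:null} is a one-dimensional wave equation with a globally Lipschitz nonlinearity, so Cauchy and Goursat problems can be solved there without restriction.
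In particular, $\psi$ extends smoothly to $\{t\geq0,\ u<T\}$.
The lifespan is lower semicontinuous, and on compact subsets of this region the solution depends smoothly on the data, with a finite loss of derivatives.
Finally, $\psi/r$ solves a wave equation on $\RR^{1,d+2}$ whose nonlinearity is smooth and free of derivatives.
The usual continuation criterion therefore applies: if $\psi/r$ is bounded in the backward light cone of $(t_0,0)$, where $t_0\leq T$ is finite, then $t_0<T$.

We extend $Q$ as an odd function and put $Q_\lambda(r)=Q(r/\lambda)$ and $b_0=2^\gamma a_0$. For $r>0$,
\begin{equation}\label{eq:Qmon}
0<rQ'\leq\tfrac\gamma2\sin(2Q).
\end{equation}
Indeed, $z=rQ'$ satisfies $rz'=n\sin(2Q)-(2n-1)z$, and \eqref{eq:Qmon} holds for small $r$.
For $0<Q<\frac\pi2$ we have $z'>0$ where $z=0$, and $r(z-\frac\gamma2\sin 2Q)'=-\gamma^2\sin(2Q)\cos^2Q<0$ where $z=\frac\gamma2\sin 2Q$.
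By the differential equation, the expansion \eqref{eq:Qas} may be differentiated with $r\partial_r$ any number of times.

Given a \emph{center} $v_0$ and a number $\bar v\geq v_0$, we define the outgoing \emph{slices}
\[ S_R=\{u=v_0-R,\ u\leq v\leq\min(v_0+R,\bar v)\},\qquad S_R^\delta=S_R\cap\{\sigma\geq\delta R\}. \]
Unless stated otherwise, $\bar v=v_0$.
We write $\Omega$ for the union of the $S_R$ with $R_1\leq R\leq R_0$. The choice $R_1=0$ means $0<R\leq R_0$.

\subsection{A priori bounds}

\begin{Lemma}\label{lem:comp}
Let $0\leq u\leq v<T$. If $H_1\leq h\leq H_2$ on $[u,v]$, then $Q(H_1r)\leq\psi\leq Q(H_2r)$ at the point $(u,v)$. In particular, $|\psi|<\frac\pi2$ there.
\end{Lemma}

\begin{proof}
Let $H>H_2$ and $Y=\sigma^n(Q(Hr)-\psi)$. Then $Y_{uv}=-VY$ with $0<V\leq C\sigma^{-2}$, and $Y$ vanishes on the axis together with its gradient. Hence
\[ Y(u,v)=\iint_{u\leq u'\leq v'\leq v}VY\,du'dv' . \]
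The same identity holds at each point of this triangle, and $Y>0$ for small $\sigma>0$.
A zero of $Y$ with the least positive value of $\sigma$ would contradict it.
Now let $H\to H_2$. The lower bound follows by symmetry.
\end{proof}

Together with the continuation criterion, this shows that $h$ is unbounded if $T<\infty$.
We call $\psi$ \emph{tame} on a set if $|\psi|\leq\frac\pi2$ and $\sigma^k|\partial_v^k\psi|\leq B_k$ there for all $k$.

\begin{Lemma}\label{lem:tame}
Suppose $|\psi|\leq\frac\pi2$ on $\Omega$, and let $K\geq n+1$.
Then $\psi$ is tame on $\Omega$, and $B_1,\dots,B_K$ depend only on the corresponding bounds on $S_{R_0}$.
If $v_0=\bar v=T<\infty$, then on the union of all slices with $R$ sufficiently small these constants depend only on $d$ and $K$.
\end{Lemma}

\begin{proof}
Let $\Lambda$ be the supremum of $\sigma^{K-n}|\partial_v^K(\sigma^n\psi)|$ over $\Omega$. It is finite if $R_1>0$.
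Interpolation on the intervals $[v-\frac\sigma2,v]$ gives $\sigma^j|\partial_v^j\psi|\leq C(1+\Lambda)^{j/K}$ for $j\leq K$.
By \eqref{eq:null} and the chain rule,
\[ |\partial_u\partial_v^K(\sigma^n\psi)|\leq C\sigma^{n-K-1}(1+\Lambda)^{1-1/K}. \]
Integrating in $u$, we bound $\Lambda$ by its value on $S_{R_0}$ plus $C(1+\Lambda)^{1-1/K}$. This proves the first claim.
For the second, let $\Lambda(R)$ be the supremum over all slices of size at most $R$.
Integrating back to $S_{3R}$ gives $\Lambda(R)\leq\frac13\Lambda(3R)+C(1+\Lambda(3R))^{1-1/K}$, so that $\limsup_{R\to0}\Lambda(R)\leq C$.
\end{proof}

We call a solution $\Psi$ \emph{monotone} on a set if, at each point, the pair $(\Psi,\sigma\Psi_v)$ lies within distance $\epsilon_*$ of
\[ \mc K=\{(x,a): 0\leq x\leq\tfrac\pi2,\ 0\leq a\leq\tfrac45\sin(2x)\}. \]
Here $\epsilon_*=\epsilon_*(d)>0$ is fixed by the next lemma. The constants $0$ and $\frac\pi2$ are monotone, and so is $Q_\lambda$ by \eqref{eq:Qmon}.

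\begin{Lemma}\label{lem:energy}
If $\epsilon_*$ is small enough, the following holds.
Let $\psi$ and $\Psi$ be solutions with $|\psi|\leq\frac\pi2$ and $\Psi$ monotone, and let $Y=\sigma^n(\Psi-\psi)$.
There is a function $\mc V$ with $0\leq\mc V\leq C\sigma^{-2}Y^2$ such that
\begin{equation}\label{eq:energy}
\partial_u(Y_v^2)+\partial_v\mc V+C^{-1}\sigma^{-3}Y^2\leq0 .
\end{equation}
In particular, $\|Y_v\|_{L^2(S_R)}$ is nondecreasing in $R$.
\end{Lemma}

The proof is given in \S\ref{app:energy}.

\subsection{The difference of two solutions}
Let $M\geq1$ and $K\geq M+n+10$ be integers. Except in \S\ref{sec:end}, we only need $M\in\{1,3\}$, and $K$ is fixed accordingly.
Constants may depend on $d$, $M$, $K$ and finitely many $B_k$.
For a function $\varphi$ and $Y=\sigma^n\varphi$ we define the scale-invariant norm
\[ \nr{\varphi}_R=R^{\frac12-n}\Big(\|Y_v\|_{L^2(S_R)}+\sum_{k\leq K}\sup_{S_R}\sigma^{k-\frac12}|\partial_v^kY|\Big). \]
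If $\varphi$ is a difference of tame functions, then $\nr\varphi_R\leq C$. Moreover, by interpolation, for every $\eta>0$ there is $\delta>0$ such that
\begin{equation}\label{eq:small}
|\varphi|\leq\delta\ \text{ on }S_R^\delta\quad\Longrightarrow\quad\nr\varphi_R\leq\eta .
\end{equation}

We linearize at one of two \emph{base points},
\[ (\psi_\flat,\mu)=(\tfrac\pi2,\gamma)\quad\text{or}\quad(\psi_\flat,\mu)=(0,-1). \]
In both cases $\nu=n-\mu>1$ satisfies $\nu(\nu-1)=F'(\psi_\flat)$.
Given a solution $\psi$ and a \emph{reference solution} $\Psi$, we put $\varphi=\Psi-\psi$ and $U=\sigma^\mu\varphi$, and we define
\begin{equation}\label{eq:abel}
c=\frac{\Gamma(\nu)}{\Gamma(2\nu)}\,\sigma^{1-\nu}D^\nu\big(\sigma^{2\nu-1}U\big).
\end{equation}
Here $D^\nu$ is the Riemann--Liouville derivative in $v$, starting from $v=u$. The inverse transform is
\begin{equation}\label{eq:inv}
U(u,v)=\mc Ac(u,v):=\frac{\Gamma(2\nu)}{\Gamma(\nu)^2}\int_0^1c(u,u+s\sigma)(s-s^2)^{\nu-1}ds ,
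\end{equation}
and $\mc A1=1$. For the linearized equation, $c$ would be independent of $u$.
Let
\[ \Pi=\sum_{k<M}c_k(R)(v-v_0)^k,\qquad c_k(R)=\tfrac1{k!}\partial_v^kc(v_0-R,v_0), \]
be the Taylor polynomial of $c$ on $S_R$. We set
\begin{align*}
N(R)&=R^\mu\nr\varphi_R, & E(R)&=\sup_{R\leq R'\leq R_0}(R/R')^{M-\frac12}N(R'),\\
P(R)&=\sum_{k<M}R^k|c_k(R)|, & m(R)&=\nr{\psi-\psi_\flat}_R+\nr{\Psi-\psi_\flat}_R .
\end{align*}
The next proposition says that the coefficients $c_k$ vary slowly and control the whole difference.

\begin{Proposition}\label{prop:main}
Let $\psi$ and $\Psi$ be tame on $\Omega$, let $\Psi$ be monotone there, and let $R_1\leq R\leq R_0$.
\begin{enumerate}
\item[(a)] For $\delta>0$ and $k\leq M+3$ we have, on $S_R^\delta$,
\[ R^k|\partial_v^kc|\leq C_\delta N(R),\qquad R^{k+1}|\partial_u\partial_v^kc|\leq C_\delta\, m(R)^{1/3}N(R). \]
\item[(b)] For all $\delta,\eta>0$ there are $L,\epsilon>0$ such that, if $LR\leq R_0$ and $m\leq\epsilon$ on $[R,LR]$, then on $S_R^\delta$
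\[ |U-\mc A\Pi|+\sum_{k\leq M+3}R^k|\partial_v^k(c-\Pi)|\leq\eta E(R). \]
\item[(c)] There is $\epsilon>0$ such that, if $m\leq\epsilon$ on $[R,R_0]$, then
\[ E(R)\leq C\sup_{R\leq R'\leq R_0}(R/R')^{M-\frac12}P(R')+C(R/R_0)^{M-\frac12}N(R_0). \]
\item[(d)] If $R\geq R_0/L$, then $N(R)\leq C_LN(R_0)$.
\end{enumerate}
\end{Proposition}

The proof is given in \S\ref{app:main}. We first draw a consequence for $M=1$. Put $m_\Psi(R)=\nr{\Psi-\psi_\flat}_R$ and
\[ J=\sup_{R_1\leq R\leq R_0}\big(m_\Psi(R)+R^{-\mu}N(R_0)\big)^{1/3}+\int_{R_1}^{R_0}m_\Psi(R)^{1/3}\,\frac{dR}R . \]

\begin{Lemma}\label{lem:pers}
In the setting of Proposition \ref{prop:main}, suppose that $J$ is sufficiently small. Then
\begin{gather*}
|c_0(R)-c_0(R_0)|\leq CJN(R_0),\\
N(R)\leq C|c_0(R_0)|+C\big(J+(R/R_0)^{1/2}\big)N(R_0)\leq CN(R_0).
\end{gather*}
Given $\eta>0$, there is $L$ such that for $J$ small enough and $R\leq R_0/L$ we have, on $S_R^{1/2}$,
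\[ |U-c_0(R_0)|+\sum_{k\leq2}R^k|\partial_v^k(c-c_0(R_0))|\leq\eta N(R_0). \]
\end{Lemma}

\begin{proof}
Assume $N\leq C_1N(R_0)$ on $[R,R_0]$ for a large constant $C_1$. Then $m(R')\leq2m_\Psi(R')+C_1R'^{-\mu}N(R_0)$ there, so that both $\sup m^{1/3}$ and $\int m^{1/3}dR'/R'$ are at most $CC_1^{1/3}J$.
Part (a) gives $|c_0(R)-c_0(R_0)|\leq CC_1^{4/3}JN(R_0)$.
Part (c) then gives the stated bound for $E(R)$, which improves the assumption if $J$ is small.
The first two claims follow by continuity in $R$, and the last one follows from (b).
\end{proof}

\subsection{Solutions near the equator}
From now on we write $y=\frac\pi2-\psi$. Unless another choice is named, $\Psi=\psi_\flat=\frac\pi2$, so that $U=\sigma^\gamma y$ and $m(R)=\nr y_R$.
For $\psi=Q_\lambda$, the expansion \eqref{eq:Qas} and the kernel estimate \eqref{eq:kernel} below give
\begin{equation}\label{eq:Qnorm}
\nr{Q_\lambda}_R\leq CR/\lambda,\qquad N(R)\leq C\lambda^\gamma,\qquad
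\sigma^k\partial_v^k(c-b_0\lambda^\gamma)=o(\lambda^\gamma)\ \text{ as }\sigma/\lambda\to\infty .
\end{equation}
In the next four lemmas, $\bar v\leq T$ is finite and $\psi$ is tame on the triangle $\{v_0-R_0\leq u\leq v\leq\bar v\}$, from which the point $u=v=T$ is removed if necessary.

\begin{Lemma}\label{lem:eps}
If $\nr\psi_{R_0}$ is sufficiently small, then $v_0<T$ and $|h(v_0)|\leq C\nr\psi_{R_0}/R_0$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{lem:pers} with $\Psi=\psi_\flat=0$ and $R_1=0$, at each center $t\in[v_0-\frac12R_0,v_0)$, starting from the ray $u=v_0-R_0$.
As $R\to0$, the quantity $N(R)$ tends to a fixed positive multiple of $|h(t)|$.
Hence $|h(t)|\leq C\nr\psi_{R_0}/R_0$. Since $h$ is bounded, $v_0<T$.
\end{proof}

\begin{Lemma}\label{lem:core}
For all $A,\eta>0$ there is $\epsilon>0$ with the following property. Put $b=c_0(R_0)$ and suppose that
\[ N(R_0)\leq A|b|,\qquad \nr y_{R_0}\leq\epsilon . \]
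Then $b>0$ and $v_0<T$, and $\lambda=(b/b_0)^{1/\gamma}$ satisfies
\begin{equation}\label{eq:close}
|\lambda h(v_0)-1|\leq\eta,\qquad \nr{Q_\lambda-\psi}_R\leq\eta\quad\text{for }0<R\leq R_0 .
\end{equation}
\end{Lemma}

\begin{proof}
By the last part of Lemma \ref{lem:pers}, $|U-b|\leq\frac12|b|$ somewhere on a later slice. Since $U\geq0$ and $N(R_0)>0$, it follows that $b>0$.
Note that $(\lambda/R_0)^\gamma\leq C\epsilon$.

Now take $\Psi=Q_\lambda$ and mark the corresponding quantities with a tilde.
By \eqref{eq:Qnorm}, $\tilde N(R_0)\leq C(A+1)b$, and $\tilde c_0(R_0)=o(b)$ as $\epsilon\to0$.
Let $\eta'>0$. Choosing first $L'$ large and then $\epsilon$ small, we obtain from Lemma \ref{lem:pers} that $\nr{Q_\lambda-\psi}_R\leq\eta'$ on $[R_0/L',R_0]$ and
\[ \tilde N(R_0/L')\leq\eta'b . \]
We restart from this slice. Since $m_\Psi(R)\leq C(\lambda/R)^\gamma$, Lemma \ref{lem:pers} gives $\tilde N(R)\leq C\eta'b$ for $R\geq L\lambda$, where $L$ is a large constant independent of $\eta'$.
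By Proposition \ref{prop:main}(d), the bound persists down to $R=\lambda/L$.
Thus $\nr{Q_\lambda-\psi}_R\leq C\eta'$ for $R\geq\lambda/L$.

For $R\leq\lambda/L$ we use Lemma \ref{lem:pers} at the base point $0$, where $m_\Psi(R)\leq CR/\lambda$.
It gives $\nr{Q_\lambda-\psi}_R\leq C\eta'R/\lambda$.
Hence $\nr\psi_R\to0$, and $v_0<T$ by Lemma \ref{lem:eps}.
Dividing by $R$ and letting $R\to0$, we find $|h(v_0)-1/\lambda|\leq C\eta'/\lambda$.
\end{proof}

If the solution exists for some time after $v_0$, the condition on $b$ can be dropped.
The reason is that the positivity of $U$ on both sides of $v_0$ prevents $c_1$ from dominating $c_0$.

\begin{Lemma}\label{lem:harnack}
For every $\eta>0$ there is $\epsilon>0$ with the following property.
If $\bar v\geq v_0+\frac12R_0$ and $\nr y_{R_0}\leq\epsilon$, then \eqref{eq:close} holds for some $\lambda\leq\eta R_0$, with the slices in \eqref{eq:close} cut off at $v=v_0$.
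\end{Lemma}

\begin{proof}
Take $M=3$ and $R_0=1$, and let $\epsilon\ll\epsilon_1\ll1$. The constants below do not depend on $\epsilon_1$.
Since $v_0<T$, the norm $\nr y_R$ tends to a fixed positive constant as $R\to0$.
Let $R_1$ be the largest $R$ with $\nr y_R=\epsilon_1$. By Proposition \ref{prop:main}(d), $R_1\to0$ as $\epsilon\to0$.
On $[R_1,1]$ we have $E(R)\leq\epsilon_1R^\gamma$, and since $\gamma<2$, part (a) gives
\[ P(R)\leq C\epsilon_1R^\gamma,\qquad R^2|c_2(R)|\leq C(\epsilon+\epsilon_1^{4/3})R^\gamma . \]
Apply (c) at $R_1$, and let $R_2$ realize the supremum there. Then $P(R_2)\geq C^{-1}\epsilon_1R_1^\gamma(R_2/R_1)^{5/2}$.
It follows that $R_2\leq CR_1$ and that, with $Z=\epsilon_1R_2^\gamma$ and a constant $a>0$,
\[ |c_0(R_2)|+R_2|c_1(R_2)|\geq aZ . \]
By (b), we have $|c-c_0-c_1(v-v_0)|\leq aZ/10$ on $S_{R_2}$ for $|v-v_0|\leq\frac12R_2$.

If $|c_0(R_2)|\leq aZ/10$, then $c\leq-aZ/4$ at one of the points $v_0\pm\frac12R_2$.
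Lemma \ref{lem:core}, applied with that point as center, excludes this.
Hence $|c_0(R_2)|\geq aZ/10$, and Lemma \ref{lem:core} applies at $v_0$, starting from $S_{R_2}$.
It gives \eqref{eq:close} for $R\leq R_2$, with $\lambda^\gamma\leq CZ$.
For $R\geq R_2$, both $\psi$ and $Q_\lambda$ are within $C\epsilon_1$ of $\frac\pi2$ in the norm $\nr\cdot_R$.
\end{proof}

\begin{Lemma}\label{lem:decay}
Let $v_0=\bar v=T$ and suppose that $\nr y_R\leq\epsilon$ for all $R\leq R_0$, with $\epsilon$ sufficiently small.
Then $\psi$ is monotone on the triangle $\{T-\frac12R_0\leq u\leq v\leq T\}$, and for $R\leq R_0$,
\begin{gather*}
N(R)\leq C(R/R_0)^2N(R_0),\\
|c_0(R)|+R|c_1(R)|+R^2|c_2(R)-c_2(R_0)|\leq C\nr y_{R_0}^{1/3}(R/R_0)^2N(R_0).
\end{gather*}
\end{Lemma}

\begin{proof}
At points with $\sigma\geq T-v$, the pair $(\psi,\sigma\psi_v)$ is close to $(\frac\pi2,0)$.
At points with $\sigma\leq T-v$, apply Lemma \ref{lem:harnack} with center $v$, size $T-v$ and $\bar v=T$. It shows that the pair is close to $(Q_\lambda,rQ_\lambda')$. This proves monotonicity.

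Take $M=3$ and $R_0=1$. Then $E(R)\leq\epsilon R^\gamma$. Since $\gamma>1$, part (a) of Proposition \ref{prop:main} shows that $c_0$ and $c_1$ tend to $0$, and that
\begin{equation}\label{eq:modes}
|c_0(R)|+R|c_1(R)|+R^2|c_2(R)-c_2(1)|\leq C\int_0^R\frac R\rho\,m^{1/3}E\,\frac{d\rho}\rho+C\int_R^1\frac{R^2}{\rho^2}\,m^{1/3}E\,\frac{d\rho}\rho .
\end{equation}
Fix $\beta\in(\gamma,2)$. For $\tau>0$, the number $X=\sup_R E(R)/(R^\beta+\tau R^\gamma)$ is finite.
The right-hand side of \eqref{eq:modes} is at most $C\epsilon^{1/3}X(R^\beta+\tau R^\gamma)$.
Thus (c) gives $X\leq CN(1)+C\epsilon^{1/3}X$, and so $X\leq CN(1)$.
Letting $\tau\to0$, we get $E(R)\leq CN(1)R^\beta$ and $m(R)\leq CN(1)R^{\beta-\gamma}$.

We repeat the argument with the weight $R^2+\tau R^\beta$. Now $m^{1/3}$ is integrable against $d\rho/\rho$, and the right-hand side of \eqref{eq:modes} is at most $CN(1)^{1/3}X(R^2+\tau R^\beta)$. Both estimates follow.
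\end{proof}

\subsection{End of the proof}\label{sec:end}
Assume \eqref{eq:hyp}. We may suppose that $h>0$ near $T$, and we take $T$ as center.
By Lemmas \ref{lem:comp} and \ref{lem:tame}, on small slices $\psi$ is tame with constants that depend only on $d$, and
\[ Q(H_0r/R)\leq\psi\leq\tfrac\pi2\qquad\text{on }S_R . \]
If $H_0=H_0(d)$ is large, then \eqref{eq:small} shows that Lemma \ref{lem:decay} applies. Hence $\nr y_R\to0$.
By \eqref{eq:small}, this holds for every choice of $K$.

\smallskip\noindent\emph{The profile.}
Lemma \ref{lem:harnack} with center $t$, size $T-t$ and $\bar v=T$ gives $\lambda(t)=o(T-t)$ such that \eqref{eq:close} holds with $\eta\to0$ as $t\to T$.
Fix $L$ and let $0\leq s\leq L\lambda(t)$.
At the point with $v=t-s$ and $\sigma=\lambda(t)$, the solution is close to both $Q_{\lambda(t)}$ and $Q_{\lambda(t-s)}$.
Therefore $h(t-s)/h(t)\to1$, uniformly in $s$.
Applying this at time $t+s$, as long as $h(t+s)\leq2h(t)$, we also obtain $h(t+s)/h(t)\to1$ by continuity.
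Lemma \ref{lem:comp} now yields $\psi(t,r/h(t))\to Q(r)$ locally uniformly.

\smallskip\noindent\emph{The rate.}
Fix a large $M$, a corresponding $K$, and an irrational $\alpha\in(0,\frac{2-\gamma}3)$.
Starting from a sufficiently small slice, Lemma \ref{lem:decay} gives $N(R)=O(R^2)$ and $m(R)^{1/3}=O(R^\alpha)$.
Suppose that $N(R)=O(R^\beta)$, where $\beta=2+j\alpha<M-1$ for an integer $j\geq0$. By Proposition \ref{prop:main}(a),
\[ c_k'(R)=O(R^{\beta+\alpha-k-1}). \]
For $k>\beta+\alpha$ this gives $c_k=O(R^{\beta+\alpha-k})$.
For $k<\beta+\alpha$ it shows that $c_k$ has a limit, which it approaches at the rate $R^{\beta+\alpha-k}$. The limit vanishes if $k<\beta$.
If all these limits vanish, then (c) gives $N(R)=O(R^{\beta+\alpha})$ and we continue.
Otherwise there are an integer $\ell\in[\beta,\beta+\alpha)$ and $\kappa\neq0$ such that, by (c) and (b),
\begin{equation}\label{eq:order}
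N(R)=O(R^\ell),\qquad c=\kappa(T-v)^\ell+o(R^\ell)\quad\text{on }S_R^{1/2}.
\end{equation}
Since $M$ is arbitrary, either \eqref{eq:order} holds for some $\ell\geq2$, or $N(R)=O(R^j)$ for all $j$.

In the first case, apply Lemma \ref{lem:core} with center $t$ and size $T-t$. It shows that $\kappa>0$ and
\[ (T-t)^{\ell/\gamma}h(t)\to(b_0/\kappa)^{1/\gamma}. \]
In the second case, take $t$ as center and let $N_0$ be the value of $N$ on the slice of size $T-t$.
Lemma \ref{lem:pers} shows that $\nr y_R$ is small at $R=LN_0^{1/\gamma}$, for a large constant $L$.
Comparing with \eqref{eq:close}, we find $\lambda(t)\leq LN_0^{1/\gamma}$, which is $O((T-t)^j)$ for all $j$.
This proves Theorem \ref{thm:class}. \qed

\section{Proof of Theorem \ref{thm:meagre}}

\subsection{A transversal direction}
We construct a perturbation of the data that adds a constant to $c$.

\begin{Lemma}\label{lem:dir}
There is a constant $A=A(d)$ with the following property.
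Let $\mb f\in\mc X$, $0<u_0<T(\mb f)$ and $R_0,\eta>0$.
There are a compactly supported $\mb g\in\mc X$, a neighborhood of $\mb f$, a $C^k$ norm $\|\cdot\|$ on a bounded interval, and $\eta_0>0$ such that the following holds.
Suppose that $\psi$ and $\Psi$ have data $\mb f_1$ and $\mb f_2$ in this neighborhood, and that
\begin{equation}\label{eq:cone}
\|\mb f_1-\mb f_2-p\mb g\|\leq\eta_0|p|
\end{equation}
for some $p\neq0$. Then for every center $v_0$ with $\frac12R_0\leq v_0-u_0\leq2R_0$, the difference $\Psi-\psi$ satisfies $N\leq A|p|$ and $|c_0-p|\leq\eta|p|$ on the slice $u=u_0$.
\end{Lemma}

\begin{proof}
Fix a smooth function $\chi$ that vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$.
On $u=u_0$, let $U_\chi=\mc A[\chi(\sigma/R_0)]$. It vanishes for $\sigma\leq\frac14R_0$.
Linearize Eq.~\eqref{eq:null} at the solution with data $\mb f$, and solve the linear equation in $u\leq u_0$ with the value $-\sigma^{-\gamma}U_\chi$ on $u=u_0$ and the value $0$ for $v\leq u_0+\frac14R_0$.
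This is a Goursat problem away from the axis. For this purpose the coefficient may be extended smoothly to $t<0$ in any way.
Let $\mb g$ be the Cauchy data of the solution at $t=0$, cut off in $r\geq u_0+3R_0$.
The claim follows from the smooth dependence of the solution on the data. The constant $A$ is independent of $R_0$ by scaling.
\end{proof}

\subsection{A Sard-type argument}
Fix a small $\epsilon=\epsilon(d)$. For rational $u_0,R_0>0$, let $\mc Z$ be the set of data with the following properties:
\begin{itemize}
\item $\frac12R_0\leq T-u_0\leq R_0$ and $T>2R_0$;
\item with center $T$, the solution is tame on $S_R$ for $R\leq2R_0$, with the universal constants of Lemma \ref{lem:tame}, and $\nr y_R\leq\epsilon$ for these $R$.
\end{itemize}
By \S\ref{sec:end}, the countably many sets $\pm\mc Z$ cover the set in Theorem \ref{thm:meagre}. It suffices to show that $\mc Z$ is nowhere dense.

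Suppose that $\mc Z$ is dense in an open set. Choose $\mb f\in\mc Z$ in that set, and take $\mb g$ from Lemma \ref{lem:dir} with $\eta=\frac14$.
We claim that there is $\delta>0$ such that, if $\mb f_1,\mb f_2\in\mc Z$ are near $\mb f$ and satisfy \eqref{eq:cone} with $|p|$ small, then
\begin{equation}\label{eq:sard}
|T(\mb f_1)-T(\mb f_2)|\geq\delta|p|^{1/2}.
\end{equation}
Suppose not. Take the smaller of the two blowup times as center, and the corresponding solution as reference.
By Lemma \ref{lem:decay}, the reference is monotone for $u\geq u_0$.
Moreover, both solutions satisfy $\nr y_R\leq C\epsilon(R/R_0)^{2-\gamma}$ for $R\geq R_1:=\delta|p|^{1/2}$.
Since $\gamma<2$, we have $J\leq C\epsilon^{1/3}+o(1)$ as $p\to0$.
Lemma \ref{lem:pers} thus shows that the difference satisfies $|c_0(R_1)|\geq\frac12|p|$.
On the other hand, Proposition \ref{prop:main}(a) gives $|c_0(R_1)|\leq C\epsilon R_0^{\gamma-2}\delta^2|p|$.
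For small $\delta$ this is a contradiction, and \eqref{eq:sard} is proved.

Now fix a small $s_0>0$ and let $j$ be a large integer. For $0\leq i\leq j$, choose an element of $\mc Z$ very close to $\mb f+\frac ijs_0\mb g$.
By \eqref{eq:sard}, the $j+1$ blowup times are separated by at least $\delta(s_0/j)^{1/2}$.
They all lie in an interval of length $R_0$, which is impossible for large $j$. \qed

\section{Proof of Theorem \ref{thm:thr}}\label{sec:thr}

Let $\psi_*$ be the solution with data $\mb f_*$, and let $T_*$ be its blowup time. We may assume that $h\to+\infty$.
In this section constants may depend on $\psi_*$. We take $M=3$, except when we invoke Lemma \ref{lem:pers}.

\subsection{Estimates beyond the light cone}
With center $T_*$, the analysis in \S\ref{sec:end} gives $N(R)\leq CR^2$, $c_0=o(R^2)$, $c_1=o(R)$ and $c_2\to\kappa>0$.
We claim that, for some $\bar v>T_*$, the solution $\psi_*$ is tame on all small extended slices and satisfies
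\begin{equation}\label{eq:two}
N(R)\leq CR^2,\qquad \sum_{k\leq2}R^k\big|\partial_v^k\big(c-\kappa(v-T_*)^2\big)\big|=o(R^2)\quad\text{on }S_R^{1/2}.
\end{equation}

The coefficients $c_k$ do not depend on $\bar v$.
Fix a large $L$ and then a small $R_*$.
By continuity we can choose $\bar v>T_*$ such that, for $R_*/L\leq R\leq R_*$, the bounds $N(R)\leq CR^2$ and $|\psi_*|<\frac\pi2$ hold on the extended slices, and the constants $B_k$ that we need at most double.
Now decrease $R$, as long as $|\psi_*|\leq\frac\pi2$ on $S_R$ and $m(R)$ is small enough for Proposition \ref{prop:main}.
Lemma \ref{lem:tame} and part (c) give $E(R)\leq CR^2$, hence $m(R)\leq CR^{2-\gamma}$.
Since $\mc A[(v-T_*)^2]\geq C^{-1}R^2$ on $S_R^1$, part (b) gives $U>0$ there.
Thus $0<y\leq CR^{2-\gamma}$ for $v\geq T_*$, and both assumptions are improved.
They therefore hold for all $R\leq R_*$, and \eqref{eq:two} follows from (b).

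\subsection{Nearby solutions}\label{sec:near}
We choose parameters in the following order: $\eta$ small, $L$ large, $R_0$ small, $\eta_1$ small, and finally a small neighborhood $\mc N$ of $\mb f_*$. We put
\[ u_0=T_*-R_0,\qquad u_1=T_*-\tfrac14R_0, \]
and we fix any $T_1\in[T_*+\frac23R_0,T_*+R_0]$. The rest of the section uses the solutions only in $\{u\geq u_0,\ v\leq T_1\}$.

Solutions with data in $\mc N$ satisfy \eqref{eq:two} on the slices with center $T_*$, $\bar v=T_1$ and $\eta_1R_0\leq R\leq R_0$, with $\eta R^2$ in place of $o(R^2)$.
By Lemmas \ref{lem:comp} and \ref{lem:tame}, they are uniformly tame on $\{u_0\leq u\leq v\leq\min(T,T_1)\}$.
If $T\in[T_*+\eta_1R_0,T_1]$, we could apply Lemma \ref{lem:core} with center $T$ on the slice $u=2T_*-T$, which is absurd.
As $T$ is lower semicontinuous, for data in $\mc N$ we have
\begin{equation}\label{eq:dich}
T>T_1\qquad\text{or}\qquad|T-T_*|\leq\eta_1R_0 .
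\end{equation}
Let $\mc S\subset\mc N$ be the open set of data with $T>T_1$.

\subsection{Critical solutions}\label{sec:crit}
We call a solution with data in $\mc N$ \emph{critical} if $T\leq T_1$ and it satisfies the hypothesis of Lemma \ref{lem:decay} for all $R\leq T-u_0$. In particular, $\psi_*$ is critical.
By that lemma, a critical solution is monotone for $u\geq u_1$ and satisfies, with center $T$,
\begin{equation}\label{eq:crit}
N(R)\leq CR^2,\qquad |c_0|+R|c_1|+R^2|c_2-\kappa|\leq C\eta R^2 .
\end{equation}
By \S\ref{sec:end}, it is of type II and order $2$.

\begin{Lemma}\label{lem:bdry}
Every $\mb f\in\mc N\cap\partial\mc S$ is critical.
\end{Lemma}

\begin{proof}
Since $\mc S$ is open, the second alternative in \eqref{eq:dich} holds for $\mb f$.
Choose $t_i\uparrow T$ with $|h(t_i)|\to\infty$, and solutions $\psi_j$ with data in $\mc S$ that converge to $\mb f$.
Lemma \ref{lem:harnack} applies to $\psi_j$ with center $t_i$ and $\bar v=T_1$, starting from $u=u_0$.
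It gives $\nr{Q_{\lambda_{ij}}-\psi_j}_R\leq\epsilon$ for all $R\leq t_i-u_0$, where $\epsilon$ is the constant of Lemma \ref{lem:decay} and $\lambda_{ij}\asymp1/\partial_r\psi_j(t_i,0)$.
Let $j\to\infty$ and then $i\to\infty$. Then $\lambda_{ij}\to0$, and we obtain $\nr y_R\leq\epsilon$ with center $T$ for all $R\leq T-u_0$.
\end{proof}

\subsection{Comparison with a critical solution}
Take $\mb g$ from Lemma \ref{lem:dir}, applied to $\mb f_*$ with $u_1$ and $\frac14R_0$ in place of $u_0$ and $R_0$.

\begin{Lemma}\label{lem:cmp}
Let $\Psi$ be critical with blowup time $T_c$, and let $\psi$ have data in $\mc N$. Suppose that the data satisfy \eqref{eq:cone} with $|p|$ small.
If $p<0$, then $T<T_c$. If $p>0$, then $T>T_1$ and
\[ h(t)\asymp\big(p+(t-T_c)^2\big)^{-1/\gamma}\qquad\text{for }|t-T_c|\leq R_0/(4L). \]
\end{Lemma}

\begin{proof}
Take $v_0=\min(T,T_c)$ as center, and mark the quantities belonging to $\Psi-\psi$ with a tilde.
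Unmarked quantities belong to $\frac\pi2-\psi$.
Let $\delta>0$ be a small constant and $R_1=\max(T_c-v_0,\delta|p|^{1/2})$.
By \eqref{eq:crit}, $m_\Psi(R)\leq CR^{2-\gamma}$ for $R\geq R_1$, so $J$ is small. Lemma \ref{lem:pers}, started from $u=u_1$, gives $\tilde N(R)\leq C|p|$ for $R\geq R_1$, and
\begin{equation}\label{eq:diff}
|\tilde c_0-p|+R|\tilde c_1|+R^2|\tilde c_2|\leq C\eta|p|\qquad\text{for }R_1\leq R\leq R_0/L .
\end{equation}

Let $p<0$ and suppose that $T\geq T_c$. At $R=\delta|p|^{1/2}$ we have $c_0\leq CR^2+\frac12p\leq\frac14p$ and $N\leq C|p|$.
Moreover, $\nr y_R\leq C_\delta|p|^{1-\gamma/2}$ is small. This contradicts the sign of $b$ in Lemma \ref{lem:core}.

Let $p>0$ and suppose that $T\leq T_c$. Put $R=T_c-T+p^{1/2}$.
By \eqref{eq:crit}, Proposition \ref{prop:main}(b) for $\frac\pi2-\Psi$, and \eqref{eq:diff},
\[ c_0(R)=\kappa(T_c-T)^2+p+O(\eta R^2)\asymp R^2,\qquad N(R)\leq CR^2 . \]
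Lemma \ref{lem:core} then says that the center $T$ is a regular point, which is absurd. Hence $T>T_c$.

We keep the center $T_c$ and extend the slices up to $\bar v=\min(T,T_1)$.
For $R\geq p^{1/2}$ we have $P(R)\leq CR^2$, by \eqref{eq:crit} and the bound on $\tilde N$.
Proposition \ref{prop:main}(c) and continuity in $R$ give $N(R)\leq CR^2$ on the extended slices.
Then (b), \eqref{eq:crit} and \eqref{eq:diff} give
\[ c=\kappa(v-T_c)^2+p+O(\eta R^2)\quad\text{on }S_R^{1/2},\qquad p^{1/2}\leq R\leq R_0/L . \]
Let $t\leq\bar v$ with $|t-T_c|\leq R_0/(4L)$, and put $R=2|t-T_c|+p^{1/2}$.
Then $c\asymp R^2$ at the point of $S_R$ with $v=t$.
Lemma \ref{lem:core} with center $t$ gives $t<T$ and $h(t)\asymp R^{-2/\gamma}$.
This excludes the second alternative in \eqref{eq:dich}, and so $T>T_1$.
\end{proof}

\subsection{End of the proof}
Choose $s_0$ and then $\mc U$ small.
Comparing with $\psi_*$ by Lemma \ref{lem:cmp}, we see that $\mb f+s_0\mb g\in\mc S$ and $\mb f-s_0\mb g\notin\overline{\mc S}$ for $\mb f\in\mc U$.
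Hence the segment between these points meets $\partial\mc S$ at some parameter $s_*(\mb f)\in(-s_0,s_0)$.
By Lemma \ref{lem:bdry}, the corresponding solution is critical, which proves (i).
Lemma \ref{lem:cmp} gives (ii) and (iii).
It also shows that each segment contains only one critical point, so $s_*(\mb f_*)=0$.
Finally, if $s_*(\mb f)-s_*(\mb f')>\eta_0^{-1}\|\mb f-\mb f'\|$, then the two critical solutions satisfy \eqref{eq:cone} with $p>0$.
Lemma \ref{lem:cmp} excludes this, and therefore $s_*$ is Lipschitz. \qed

\section{Proof of Theorem \ref{thm:disp}}

\subsection{A solution of order two}
Such solutions were first constructed in \cite{GIN18}. Our lemmas give a short independent proof.
Let $p_0=\frac1{100}$. For $|p|\leq p_0$, choose smooth functions $G_p$ on $[-1,\infty)$, depending smoothly on $p$, with
\[ G_p=1\text{ on }[-1,-\tfrac34],\qquad G_p\geq p_0\text{ on }[-1,-\tfrac12],\qquad G_p(v)=v^2+p\text{ for }v\geq-\tfrac12 . \]
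Let $\kappa=b_0\lambda^\gamma$ be small, and prescribe $\psi=Q_\lambda-\kappa\sigma^{-\gamma}\mc A(G_p-1)$ on $u=-1$, with $\psi=Q_\lambda$ for $v\leq-\frac34$.
Solving a Goursat problem backward, we obtain smooth data at $t=-1$ whose solution takes these values.
On $u=-1$, $v\leq1$, the solution is uniformly tame and $N\leq C\kappa$.
By \eqref{eq:Qnorm}, we have $c=\kappa(G_p+o(1))$ in $C^2[-\frac34,1]$ as $\kappa\to0$.

By Lemma \ref{lem:core}, $T$ cannot be a point of $[-\frac34,1]$ at which $G_p\geq p_0$. So either $T>1$ or $|T|\leq\frac15$.
For $p=p_0$ we get $T>1$. For $p=-p_0$ the same lemma, with center $0$, forces $T<0$.
Take $p$ on the boundary of the set where $T>1$.
The proof of Lemma \ref{lem:bdry} shows that Lemma \ref{lem:decay} applies to this solution. Hence $c_2(R)$ stays close to $\kappa$, and the order is $2$.
After a time translation, we call this solution $\psi_*$ and use the notation of Section \ref{sec:thr}.

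\subsection{Continuation past the singularity}
First take $T_1=T_*+R_0$. Let $\psi_j$ be the solutions with data $\mb f_*+s_j\mb g$, where $s_j\downarrow0$.
They exist on $\Delta=\{u_1\leq u\leq v\leq T_*+R_0\}$ and are uniformly tame there.
Starting from $u=u_0$, we apply Lemma \ref{lem:harnack} at centers $v\leq T_*+\frac1{10}R_0$ and Lemma \ref{lem:core} at the later centers.
This shows that the $\psi_j$ are monotone on $\Delta$ and that
\begin{equation}\label{eq:H}
|h(t)|\leq H\qquad\text{for }T_*+\tfrac1{10}R_0\leq t\leq T_1,
\end{equation}
with one constant $H$ for all solutions with data in $\mc S$.
By Lemma \ref{lem:energy}, the $\psi_j$ converge locally uniformly on $\Delta\cap\{\sigma>0\}$. By tameness, so do all their $v$-derivatives.
The limit $\bar\psi$ extends $\psi_*$.

\subsection{Modification of the data}
Let $T_2=T_*+\frac23R_0$. For a small $\varrho>0$, put $u_2=T_2-\varrho$.
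Let $\chi$ be smooth, with $0\leq\chi\leq1$, $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$.
We solve the backward Goursat problem in the strip $\{u_0-2R_0\leq u\leq u_2,\ v\geq T_2\}$, with the values of $\bar\psi$ on $v=T_2$ and with
\[ \tilde\psi=\chi(\sigma/\varrho)\bar\psi\qquad\text{on }u=u_2 . \]
The solution $\tilde\psi$ agrees with $\bar\psi$ for $v\leq T_2+\varrho$, and we extend it by $\bar\psi$ to $v\leq T_2$. It is smooth for $u<T_*$.
The function $\tilde Y=\sigma^n\tilde\psi$ satisfies $|\tilde Y_{uv}|\leq C\sigma^{-2}|\tilde Y|$.
By Gronwall's inequality, and by differentiating \eqref{eq:null} in $v$, we find that $\tilde Y$ is bounded in the strip and that $\partial_v^k\tilde Y=O(\sigma^{-k-1})$ for $k\geq1$.
The limit $\mc F(u)=\lim_{v\to\infty}\tilde Y(u,v)$ is smooth for $u<T_*$.

Let $u'=u_0-R_0$. We extend $\mc F$ smoothly to the left so that it vanishes for large negative $u$.
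For $u\leq u'$ and $t\geq u_0$ we define $\tilde Y$ by the Volterra equation
\[ \tilde Y(u,v)=\tilde Y(u',v)+\mc F(u)-\mc F(u')-\int_u^{u'}\!\!\int_v^\infty\sigma^{n-2}F(\sigma^{-n}\tilde Y)\,dv''du'' . \]
Its kernel is integrable in $v''$, so it has a unique solution that is bounded on bounded $u$-intervals. This solution continues $\tilde\psi$ smoothly.
By conservation of energy, the energy of $\tilde\psi$ on $\{t=u_0,\ u\leq u'\}$ and the fluxes through the outgoing rays above this set are bounded by the flux through $u=u'$ plus $C\int_{-\infty}^{u'}\mc F'(u)^2du$.
Both terms are finite.
Thus the data $\tilde{\mb f}_*$ of $\tilde\psi$ at $t=u_0$ have finite energy, and $\tilde\psi(u_0,r)\to0$ as $r\to\infty$.

We take $t=u_0$ as the new initial time. Since $\tilde\psi$ agrees with $\psi_*$ in $\{u_0\leq u<T_*,\ v\leq T_2\}$, the arguments of Section \ref{sec:thr} apply to $\tilde{\mb f}_*$ with $T_1=T_2$.

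\subsection{End of the proof}
Consider solutions $\psi$ with $T>T_2$ whose data tend to $\tilde{\mb f}_*$ and differ from $\tilde{\mb f}_*$ only on a fixed bounded set.
By Lemma \ref{lem:energy} with the references $\psi_j$, they converge to $\bar\psi$ on $\Delta\cap\{v\leq T_2,\ \sigma>0\}$.
Let $Y=\sigma^n\psi$. The difference $Y-\tilde Y$ vanishes for large negative $u$.
By Gronwall's inequality it tends to $0$ uniformly on $\{u\leq u_2,\ v\geq T_2\}$.
Integrating the differentiated equation in $u$, we see that the same is true of $\sigma^k\partial_v^k(Y-\tilde Y)$.

Now use \eqref{eq:H} and Lemma \ref{lem:comp}.
If the data are close enough to $\tilde{\mb f}_*$, then on the entire ray $u=u_2$ we have $|\psi|\leq CH\varrho$, and $\psi$ is tame with constants $B_1,\dots,B_{K+1}$ that do not depend on $\varrho$.
By Lemmas \ref{lem:comp} and \ref{lem:tame}, such bounds persist in $\{u_2\leq u\leq v<T\}$.
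If $\varrho$ was chosen small enough, \eqref{eq:small} shows that Lemma \ref{lem:eps} applies at every finite center $v_0\in(u_2,T]$, starting from $u=u_2$.
Hence $T=\infty$ and $|h(t)|\leq C/(t-u_2)$.

For large $t$, Lemma \ref{lem:comp} gives $|\psi|\leq Cr/t$ for $r\leq t^{1/2}$.
Conservation of energy gives $|\psi|\leq Cr^{1/2-n}$ for all $r$. Thus $\|\psi(t,\cdot)\|_{L^\infty}\to0$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:energy}}\label{app:energy}
Put $\xi=\psi-\Psi$ and $a=\sigma\Psi_v$, and define
\[ G(\Psi,\xi)=\sin^2(\Psi+\xi)-\sin^2\Psi-\xi\sin(2\Psi),\qquad
\mc H=\int_0^\xi\big(F(\Psi+s)-F(\Psi)\big)ds=n\big(\tfrac{n-1}2\xi^2+G\big). \]
Then $0\leq\mc H\leq C\xi^2$. Subtracting the two equations \eqref{eq:null} and multiplying by $\partial_v(\sigma^n\xi)$, we obtain
\[ \partial_u\big(\tfrac12Y_v^2\big)+\partial_v\big(\sigma^{2n-2}\mc H\big)+\sigma^{2n-3}\mc B=0,\qquad
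\mc B=n\xi\mc H_\xi-(2n-2)\mc H-a\mc H_\Psi . \]
The quotient $\mc B/\xi^2$ is a continuous function of $(\Psi,\psi,a)$.
By compactness, it suffices to show that it is bounded below by a positive constant for $(\Psi,a)\in\mc K$, $|\psi|\leq\frac\pi2$ and $\xi\neq0$.

Let $\Sigma=\psi+\Psi$, $j_0(x)=\frac{\sin x}x$ and $j_1(x)=\frac{\sin x-x\cos x}{x^2}$.
We have $G_\xi=2\cos\Sigma\sin\xi$ and $\xi G_\xi-2G=-2\xi^2j_1(\xi)\sin\Sigma$. Therefore
\begin{equation}\label{eq:B}
\frac{\mc B}{n\xi^2}=(n-1)\big(1-2j_1(\xi)\sin\Sigma\big)+2j_0(\xi)\cos\Sigma-\frac{aG_\Psi}{\xi^2},
\end{equation}
where $G_\Psi=\sin(2\psi)-\sin(2\Psi)-2\xi\cos(2\Psi)$.

We need a few facts about $j_0$ and $j_1$.
Bessel's inequality for $s\mapsto e^{ixs}$ on $[-1,1]$ gives $j_0^2+3j_1^2\leq1$.
Since $x^2j_1(x)=\int_0^xs\sin s\,ds$, we have $0\leq j_1(x)\leq\frac x3$ on $[0,\pi]$.
The function $x^3j_1'(x)=(x^2-2)\sin x+2x\cos x$ has derivative $x^2\cos x$ and is positive at $x=2$.
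So $j_1$ increases on $[0,2]$, and at its only critical point in $(0,\pi)$ it equals $x(x^4+4)^{-1/2}<0.45$.
In particular, the first bracket in \eqref{eq:B} is positive, and we may replace $n-1$ by $\frac52$.

\smallskip\noindent\emph{Case $\psi\geq0$.}
Here $G_\Psi\leq0$, because $\sin(2x)$ is concave on $[0,\frac\pi2]$. Also $|\xi|\leq\frac\pi2$, so that $|j_1(\xi)|\leq4/\pi^2$. Hence
\[ \frac{\mc B}{n\xi^2}\geq\frac52-\sqrt{25j_1^2+4j_0^2}\geq\frac52-\sqrt{4+13\cdot16/\pi^4}>0.02 . \]

\noindent\emph{Case $\psi<0$.}
Put $x=-\xi=\Psi+|\psi|\in(0,\pi]$. Then $j_1(\xi)\sin\Sigma\leq j_1(x)\min(1,x)$, and
\[ 2j_0(\xi)\cos\Sigma=\frac{\sin(2\Psi)+\sin(2|\psi|)}x\geq\frac{\sin(2\Psi)}x,\qquad G_\Psi\leq2x\cos(2\Psi). \]
With $z=\sin(2\Psi)\leq2x$ we have $\frac85|\cos(2\Psi)|-1\leq\frac35-\frac45z^2$, and $z(\frac35-\frac45z^2)\leq\min(\frac65x,\frac15)$.
Since $0\leq a\leq\frac45z$, it follows that
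\[ \frac{\mc B}{n\xi^2}\geq\frac52\Big(1-2\min(1,x)\min\big(\tfrac x3,0.45\big)\Big)-\min\Big(\frac65,\frac1{5x}\Big). \]
The right-hand side is at least $\frac{25}{12}-\frac65$ for $x\leq\frac12$, at least $\frac56-\frac25$ for $\frac12\leq x\leq1$, and at least $\frac14-\frac15$ for $x\geq1$.

This proves \eqref{eq:energy} with $\mc V=2\sigma^{2n-2}\mc H$.
The last claim follows by integration, since $Y_v$ and $\mc V$ vanish on the axis. \qed

\subsection{Proof of Proposition \ref{prop:main}}\label{app:main}
The function $Y=\sigma^n\varphi=\sigma^\nu U$ satisfies
\begin{equation}\label{eq:lin}
Y_{uv}+\frac{\nu(\nu-1)+q}{\sigma^2}\,Y=0,\qquad q=\int_0^1\big(F'(\psi+s\varphi)-F'(\psi_\flat)\big)ds .
\end{equation}
By tameness, $\sigma^k|\partial_v^kq|\leq C$.
We write $e(R)=R^{\frac12-\nu}\|Y_v\|_{L^2(S_R)}$ for the first term in $N(R)$.

\subsubsection{Higher derivatives and proof of (d)}
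We claim that
\begin{equation}\label{eq:reg}
E(R)\leq C\sup_{R\leq R'\leq R_0}(R/R')^{M-\frac12}e(R')+C(R/R_0)^{M-\frac12}N(R_0).
\end{equation}
On $S_{R'}$, for $R\leq R'\leq R_0$, put $\omega=\sigma^{1/2}R'^{\nu-\frac12}(R'/R)^{M-\frac12}$.
Let $X_k$ be the supremum of $\sigma^k|\partial_v^kY|/\omega$ over these slices.
By the Cauchy--Schwarz inequality, $X_0$ is bounded by the supremum in \eqref{eq:reg}.
If we move backward along a ray $v=\mathrm{const}$ and $\sigma$ increases to $\sigma'$, then $\omega$ grows by a factor of at most $C(\sigma'/\sigma)^{\nu+M}$.
Differentiate \eqref{eq:lin} $K-1$ times in $v$ and integrate in $u$ from $S_{R_0}$. Since $K>\nu+M$, we get
\[ X_K\leq C(R/R_0)^{M-\frac12}N(R_0)+C\max_{k<K}X_k . \]
Interpolation on the intervals $[v-\frac\sigma2,v]$ gives $X_k\leq\eta X_K+C_\eta X_0$ for $k<K$ and any $\eta>0$.
This proves \eqref{eq:reg}. Together with Lemma \ref{lem:energy}, it implies (d).

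\subsubsection{Proof of (a)}
The function $w=\sigma^{2\nu-1}U$, extended by zero to $v<u$, is of class $C^2$ and satisfies
\[ \sigma w_{uv}+(1-\nu)(w_u-w_v)=-\sigma^{-1}qw . \]
The operator $D^\alpha$ is a convolution in $v$. It commutes with $\partial_u$, and $D^\alpha(\sigma f)=\sigma D^\alpha f+\alpha D^{\alpha-1}f$.
Applying $D^{\nu-1}$ gives $\sigma\partial_uD^\nu w+(\nu-1)D^\nu w=-D^{\nu-1}(\sigma^{-1}qw)$, that is,
\begin{equation}\label{eq:cu}
\partial_uc=-\frac{\Gamma(\nu)}{\Gamma(2\nu)}\,\sigma^{-\nu}D^{\nu-1}(\sigma^{-1}qw).
\end{equation}
By scaling we may take $R=1$. The kernel of $D^\alpha$ is smooth off the diagonal. Hence, for $0<\alpha\leq n+1$, $k\leq K-n-3$ and $\delta\leq\sigma\leq2$,
\begin{equation}\label{eq:kernel}
|\partial^kD^\alpha f(\sigma)|\leq C_\delta\big(\|f\|_{C^K[\delta/2,\sigma]}+\|f\|_{L^1(0,\sigma)}\big).
\end{equation}
Since $|w|\leq\sigma^{\nu-\frac12}N$, the first bound in (a) follows from \eqref{eq:abel}.
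For the second, note that the $C^K$ norm of $q$ on $S_1^{\delta/2}$ is at most $C_\delta m$, and that
\[ |q|\leq C\min\big(1,m\sigma^{\frac12-n}\big)\leq Cm^{1/3}\sigma^{\frac13(\frac12-n)} . \]
We have $\nu-\frac12>\frac13(n-\frac12)$, because $\mu<2\leq\frac23(n-\frac12)$.
Thus $\|\sigma^{-1}qw\|_{L^1}\leq Cm^{1/3}N$, and \eqref{eq:cu} and \eqref{eq:kernel} give the claim.

\subsubsection{Proof of (b)}
Again let $R=1$, and let $\delta_1\leq\frac14\min(\delta,1)$ and $L\geq2$.
Follow a point of $S_1^{\delta_1}$ backward along $v=\mathrm{const}$. It reaches $S_L$ at a point of $S_L^{1/2}$.
For $M\leq k\leq M+3$, part (a) gives
\[ |\partial_v^kc|\leq CL^{-k}N(L)+C_{L,\delta_1}\epsilon^{1/3}E(1)\leq\big(CL^{-1/2}+C_{L,\delta_1}\epsilon^{1/3}\big)E(1)\qquad\text{on }S_1^{\delta_1}, \]
where $C$ is independent of $L$ and $\delta_1$.
By Taylor's formula, $c-\Pi$ and its derivatives up to order $M+3$ obey the same bound.

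Let $\chi$ be a smooth cutoff at scale $\delta_1$ that equals $1$ on $[0,\delta_1]$ and vanishes on $[2\delta_1,\infty)$. Then
\[ U-\mc A\Pi=\mc A\big((1-\chi)(c-\Pi)\big)-\mc A(\chi\Pi)+\mc A(\chi c). \]
The first term has just been estimated. On $S_1^\delta$, the second is at most $C_\delta\delta_1^\nu N(1)$.
The third is a constant multiple of
\[ \sigma^{1-2\nu}\int_0^{2\delta_1}(D^\nu w)(\sigma')\,\zeta(\sigma')\,d\sigma',\qquad \zeta(\sigma')=\chi(\sigma')(\sigma-\sigma')^{\nu-1}. \]
We move $D^\nu$ onto $\zeta$. The transposed derivative of $\zeta$ vanishes for $\sigma'\geq2\delta_1$, and by scaling it is bounded by $C_\delta\delta_1^{-\nu}$.
So the third term is at most $C_\delta\delta_1^{-\nu}\int_0^{2\delta_1}|w|\leq C_\delta\delta_1^{1/2}N(1)$.
Choosing $\delta_1$ small, $L$ large, and then $\epsilon$ small, we obtain (b).

\subsubsection{Proof of (c)}
Let $\mc R$ be the region between $S_{2R}$ and $S_R$ in which $v$ does not exceed its maximum on $S_R$.
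Integrating \eqref{eq:energy} over $\mc R$ gives
\[ \iint_{\mc R}\sigma^{-3}Y^2\leq C\|Y_v\|^2_{L^2(S_{2R})} . \]
Next, multiply \eqref{eq:energy} by a nondecreasing function $f(v)$ that vanishes for $v\leq v_0-\frac32R$, equals $1$ for $v\geq v_0-R$, and satisfies $f'\leq C/R$. Integration yields
\[ \|Y_v\|^2_{L^2(S_R)}\leq\|Y_v\|^2_{L^2(S_{2R}^{1/4})}+\frac CR\iint_{\mc R}\sigma^{-2}Y^2 . \]
The part of the last term with $\sigma\leq2\delta R$ is at most $C\delta\|Y_v\|^2_{L^2(S_{2R})}$, by the previous inequality.
On $S_{2R}^{1/4}$, interpolation gives $R|U_v|\leq\eta N(2R)+C_\eta\sup|U|$.
Hence, for every $\eta>0$ there is $\delta>0$ such that
\[ e(R)\leq\eta E(R)+C_\eta\sup_{R\leq R'\leq2R}\ \sup_{S_{R'}^\delta}|U| . \]
By (b), there are $L$ and $\epsilon$ such that, for $R\leq R_0/(2L)$ and $m\leq\epsilon$,
\[ e(R)\leq2\eta E(R)+C_\eta\sup_{R\leq R'\leq2R}P(R') . \]
For $R\geq R_0/(2L)$ we have $e(R)\leq C_LN(R_0)$ by (d).
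We insert these bounds into \eqref{eq:reg} and use $(R/R')^{M-\frac12}E(R')\leq E(R)$ for $R'\geq R$.
For small $\eta$, the term containing $E(R)$ is absorbed into the left-hand side, and (c) follows. \qed

\end{document}
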